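# Weight systems that do not integrate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kontsevich's theorem identifies the graded quotients of the Vassiliev filtration, tensored with $\mathbb Q$, with chord diagrams modulo the one-term and four-term relations. We show that for links this description fails at every prime. For each prime $p$ and each $r\geq 8$, the map from chord diagrams on $r$ circles to the graded quotients has an element of order $p$ in its kernel in infinitely many degrees. Every abelian group with torsion carries weight systems that are not symbols of finite type link invariants. Consequently a Kontsevich invariant of links exists over a commutative ring only when the ring is a $\mathbb Q$-algebra. For tangles with two circles and three arcs, the first failure occurs by degree $2p+2$, and the orders of the kernels have a doubly exponential lower bound. The new relations are suggested by a loop in the splicing operad and are detected by Fermat quotients of linking numbers. The case of knots is not settled here.

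## 1 Introduction

In 1993 Kontsevich [12] proved that rational finite type invariants are classified by chord diagrams (see [1], and [13] for links and tangles). To state the theorem, filter the free abelian group on oriented, ordered $r$-component links by the subgroups $F_n$ spanned by resolutions of links with $n$ double points. Let $\mathcal A_n$ be the abelian group of $n$-chord diagrams on $r$ circles, modulo the 1T and 4T relations. There is an exact sequence
$$0\to R_n\to \mathcal A_n\to F_n/F_{n+1}\to 0,$$
and the theorem says that $R_n$ is finite.

Whether $R_n$ vanishes is a question going back to Vassiliev [20]. It is the degree zero part of the problem of whether his spectral sequence degenerates. Bar-Natan and Stoimenow [3] conjectured, for knots, that weight systems can be integrated one step at a time without obstruction, and Hutchings [11] proved this for braids over the integers. The question also motivates the operadic study of spaces of knots. Budney, Conant, Koytcheff and Sinha [7] proposed to answer it with the embedding calculus tower, and Boavida de Brito and Horel [4] showed that the relevant differentials vanish at $p$ in a range depending on $p$.

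The closest negative results are two computer calculations, both at the prime $2$. Stanford [19] found that an element of order $2$ in degree $5$, due to Dogolazky and Kneissler, lies in $R_5$ for two-strand string links. He asked for an explanation of how the torsion is killed. Marino and Salvatore [16] found a nonzero mod $2$ differential for long knots, away from degree zero. We know of no published example with $R_n\neq0$ for closed links, and none at an odd prime.

The main result here is Theorem 5.3:

> *For every prime $p$ and every $r\geq 8$, the group $R_n$ for $r$-component links has an element of order $p$ for infinitely many $n$. For every abelian group $G$ with torsion there are $G$-valued weight systems, of arbitrarily large degree, that are not symbols of link invariants.*

Thus inverting finitely many primes does not repair Kontsevich's theorem, and no Kontsevich invariant of links exists over any field of positive characteristic (Corollary 5.4). In particular the groups of chord diagrams contain torsion of every prime order.

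A second result is that the missing relations are plentiful. For tangles with two circles and three arcs, Theorem 5.1 shows that $p^{2^d}$ divides $|R_{d+p+4}|\cdots|R_{d+2p+2}|$ for every $d\geq0$.

The proofs use no machine computation. We cut a link open at base points and write down a finite type function of the resulting tangle. Its dependence on the base points has unexpectedly low degree. If all weight systems integrated, we could subtract link invariants until the function itself had low degree. An identity in the free Lie ring shows that this is impossible.

Several ingredients are borrowed. The action of base point changes on Milnor invariants is due to Habegger and Lin [9]. Lin [15] built link invariants from polynomials in linking and triple linking numbers, following an existence theorem of Mellor and Thurston [17]. That integrability is governed by identities among relations is Hutchings' observation [3, 11]. The identity used here was suggested by Budney's description of the splicing operad [6], as Section 2 explains.

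The argument needs two closed components in addition to the other strands. It does not decide whether $R_n$ vanishes for knots, nor whether every $\mathbb Z$-valued weight system integrates over $\mathbb Z$.

## 2 A loop in the splicing operad

This section says where the construction comes from. No later proof depends on it.

Budney [5, 6] showed that the Seifert-fibred part of the splicing operad is generated by keychain links and cabling links, and that the keychain links give the operad $\mathcal C_2$ of little $2$-cubes. The generator of $\pi_1\mathcal C_2(2)$ is a loop of links in which two parallel keys revolve around each other. Cable the keys with winding numbers $\lambda$ and $\nu$. This gives a loop of pairs of curves $A,B$ in a solid torus.

Now place the solid torus along a curve in the complement of some other strands. If that curve links strand $k$ exactly $w_k$ times, then $A$ and $B$ link strand $k$ exactly $a_k=\lambda w_k$ and $b_k=\nu w_k$ times. So $a_kb_l=a_lb_k$ throughout the loop.

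Allowing double points between the curve and the other strands turns the loop into an identity among the relations between chord diagrams. The identity is polynomial in $\lambda$ and $\nu$. Over $\mathbb Q$ each coefficient is again an identity, and the coefficient of $\lambda^i\nu^j$ has $i$ legs on $A$ and $j$ legs on $B$. Integer combinations of these loops cannot isolate
$$\lambda^2\nu^{p+1}\quad\text{from}\quad\lambda^{p+1}\nu^2,$$
because the two functions agree modulo $p$.

The content of Lemma 4.1 is that, for chord diagrams, the first term can nevertheless be isolated without dividing by $p$. The function $\Theta$ of Section 4 is designed to detect this term and yet vanish modulo $p$ whenever $a_kb_l=a_lb_k$.

## 3 Moving the base points

We first express integrability in terms of links that have been cut open.

**Definition 3.1.** A *bottom tangle* [10] consists of finitely many labelled, oriented arcs in the upper half-space, with the two feet of each arc at fixed adjacent points on a line in the floor. Fix a subset $Z$ of the labels. The *closure* of a bottom tangle is obtained by joining the feet of each arc in $Z$ and pushing the resulting circles off the floor. Every tangle with this skeleton and boundary, singular or not, is a closure. When $Z$ contains all the labels, closures are links.

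From now on $\mathcal A_n$ and $R_n$ refer to the skeleton of the closure. By Kontsevich's theorem $R_n$ is finite.

An invariant with values in an abelian group $G$ extends to singular tangles by the rule $f(\text{double point})=f(\text{positive})-f(\text{negative})$. It has *degree* $\leq n$ if it vanishes on tangles with $n+1$ double points. Its value on a tangle with $n$ double points then depends only on the chord diagram. This function of chord diagrams is the *symbol*, and it satisfies the 1T and 4T relations.

A *weight system* is a homomorphism $\mathcal A_n\to G$. It *integrates* if it is a symbol. Put
$$O_n(G)=\operatorname{Hom}(\mathcal A_n,G)\big/\{\text{symbols}\}.$$
Fix a prime $p$ and let $\mathbb T=\mathbb Q_p/\mathbb Z_p$. Since $\mathbb T$ is divisible, a $\mathbb T$-valued weight system integrates exactly when it vanishes on $R_n$, and
$$O_n(\mathbb T)\cong\operatorname{Hom}(R_n,\mathbb T).\tag{1}$$
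The order of this group is the $p$-part of $|R_n|$.

**Definition 3.2.** Let $i\in Z$ and let $j$ be any label. Suppose that, just above the floor, a short piece of arc $j$ passes behind the two feet of arc $i$. These two crossings are then the first and last along $i$, are consecutive along $j$, and have opposite signs. Suppose the first is negative. Changing both crossings is an *$(i,j)$-move* $X\to X'$.

A move does not change the closure, since the short piece can pass underneath the closed-up circle. For an invariant $f$ of bottom tangles, we write $\delta_{ij}f$ for an invariant, if there is one, satisfying
$$f(X')-f(X)=\delta_{ij}f(X)\quad\text{for every $(i,j)$-move}.$$
We call $f$ *$n$-balanced* if $\delta_{ij}f$ exists and has degree $\leq n-1$ for all $i\in Z$ and all $j$.

Let $D$ be a diagram of $m-1$ chords on the arcs, and choose a point on arc $j$ away from the chords. Let $D'$ and $D''$ be obtained by adding a chord from this point to the beginning and to the end of arc $i$, respectively. The group $\mathcal A_m$ is the quotient of the group of diagrams on arcs by the relations $D'=D''$, for $i\in Z$.

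**Lemma 3.3.** *Let $f$ have degree $\leq m$ and symbol $W$, and suppose $\delta_{ij}f$ exists and has degree $\leq m-1$. Then $W(D')-W(D'')$ is the value on $D$ of the degree $m-1$ symbol of $\delta_{ij}f$.*

*Proof.* Take a singular bottom tangle $X$ with diagram $D$. By an isotopy, pull a short piece around the chosen point into position for an $(i,j)$-move. The move changes the first crossing from negative to positive and the last from positive to negative. So $X'-X$ is the difference of two singular tangles, with diagrams $D'$ and $D''$. Now apply $f$. ∎

Fix $n$. Let $B_m$ be the group of $n$-balanced $G$-valued invariants of degree $\leq m$. Let $C_m\subset B_m$ consist of those depending only on the closure.

**Proposition 3.4.** *For $N\geq n$, the group $B_N/(B_n+C_N)$ has a filtration whose successive quotients are subquotients of $O_{n+1}(G),\dots,O_N(G)$.*

*Proof.* Let $m>n$ and $f\in B_m$. Each $\delta_{ij}f$ vanishes on tangles with $m-1$ double points. By Lemma 3.3 the symbol of $f$ descends to $\mathcal A_m$. This defines a homomorphism $B_m\to O_m(G)$.

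If $f$ is in its kernel, then $f$ has the same symbol as some $v\in C_m$, and $f-v\in B_{m-1}$. So the images of the groups $B_m$ form the required filtration. ∎

Our balanced invariants will be built from the linking numbers $\ell_{ij}$ and Milnor's triple linking numbers $\mu_{ijk}$. Order the labels. For $a<b<c$, let $\mu_{abc}$ be the coefficient of $X_aX_b$ in the Magnus expansion of the longitude of arc $c$, using the meridians at the initial points. Extend the notation so that $\mu_{ijk}$ is alternating in its indices.

The Wirtinger presentation gives the usual Gauss diagram formula (compare [18]):
$$\mu_{abc}=\sum_{a/c\;<_c\;b/c}\epsilon\epsilon'\;+\sum_{b/a\;<_a\;a/c}\epsilon\epsilon'\;-\sum_{a/b\;<_b\;b/c}\epsilon\epsilon'.$$
Here $a/c$ denotes a crossing of $a$ over $c$, the symbol $<_c$ is the order along arc $c$, and $\epsilon,\epsilon'$ are the signs of the two crossings. In particular $\mu_{ijk}$ has degree $\leq2$. The linking numbers have degree $\leq1$.

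**Lemma 3.5.** *An $(i,j)$-move preserves all linking numbers. If $i\neq j$, it adds $\ell_{ik}$ to $\mu_{ijk}$ for every $k\neq i,j$, and preserves the triple linking numbers not involving both $i$ and $j$. If $i=j$, it preserves them all.*

*Proof.* The two changed crossings have opposite signs and involve only $i$ and $j$. So only the claim about $\mu_{ijk}$ needs checking. The crossings are adjacent along $j$, so their contributions to any sum ordered along $j$ cancel. Their contributions to the sum ordered along $i$ are as follows.

| $(i,j)$ | $(a,b)$ | $(b,a)$ | $(c,a)$ | $(c,b)$ | $(a,c)$ | $(b,c)$ |
|---|---|---|---|---|---|---|
| before | $0$ | $0$ | $0$ | $0$ | $\ell_{ab}$ | $-\ell_{ab}$ |
| after | $\ell_{ac}$ | $-\ell_{bc}$ | $\ell_{bc}$ | $-\ell_{ac}$ | $0$ | $0$ |

Each column gives the stated change. ∎

We will also use two elementary facts.

- An integer-valued polynomial in finite type invariants has degree at most its weighted degree.
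- Let $P$ be an integer-valued polynomial of degree $m$ in the linking numbers. Take a diagram with $m_{ij}$ chords between distinct arcs $i$ and $j$, where $\sum m_{ij}=m$. The symbol of $P$ on this diagram is $\prod m_{ij}!$ times the coefficient of $\prod \ell_{ij}^{m_{ij}}$. This holds because each double point acts as a difference operator in one variable.

## 4 The obstruction

Here we show that a certain dependence on the base points cannot be achieved in low degree. The algebra comes first.

Let $I$ be a set of $p+2$ letters. For a nonempty $S\subset I$, let $U_S$ be the free abelian group on the words that use each letter of $S$ exactly once. Let $L_S\subset U_S$ be the span of the iterated commutators. Let $\varepsilon:U_S\to\mathbb Z$ be the sum of the coefficients, which vanishes on $L_S$ when $|S|>1$. Write $\Sigma_S$ for the sum of all the words in $U_S$.

We need two classical facts.

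**(a)** *$U_S/L_S$ is torsion-free.* The left-normed commutators starting with a fixed letter span $L_S$. Each contains exactly one word starting with that letter, and these words are distinct.

**(b)** *If $|S|=p$, then $\Sigma_S\in L_S+pU_S$.* This is the multilinear part of Jacobson's identity $(\operatorname{ad}v)^{p-1}x\equiv\sum_i v^ixv^{p-1-i}\pmod p$, where $x\in S$ and $v$ is the sum of the other letters.

**Lemma 4.1.** *Let $\phi:\bigoplus_{\emptyset\neq S\neq I}U_S\otimes U_{I\setminus S}\to G$ be a homomorphism. Suppose that for each partition $I=\{x\}\sqcup S\sqcup T$ into nonempty sets there is $\sigma(x,S,T)\in G$ such that*
$$\phi\big([x,w]\otimes z+w\otimes[x,z]\big)=\varepsilon(w)\varepsilon(z)\,\sigma(x,S,T)\tag{2}$$
*for all $w\in U_S$ and $z\in U_T$. Then*
$$(p-1)!\sum_{x\neq y}\sigma\big(x,\,I\setminus\{x,y\},\,\{y\}\big)=0,$$
*where the sum is over ordered pairs.*

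*Proof.* For each unordered pair $\{x,y\}$, use (b) to write
$$\Sigma_{I\setminus\{x,y\}}=\lambda_{xy}+p\,u_{xy}$$
with $\lambda_{xy}$ a Lie element. Then $\varepsilon(u_{xy})=(p-1)!$. Put
$$\rho_y=\sum_{x\neq y}[x,u_{xy}].$$
For fixed $y$ we have $\sum_x[x,\Sigma_{I\setminus\{x,y\}}]=\Sigma_{I\setminus\{y\}}-\Sigma_{I\setminus\{y\}}=0$. Hence $p\rho_y=-\sum_x[x,\lambda_{xy}]$ is a Lie element. By (a), so is $\rho_y$.

Sum (2) over ordered pairs $(x,y)$, with $w=u_{xy}$ and $z=y$. The terms $u_{xy}\otimes[x,y]$ cancel in pairs. So the quantity in the statement equals $\phi(\rho)$, where
$$\rho=\sum_y\rho_y\otimes y\ \in\ \mathcal L:=\bigoplus_{\emptyset\neq S\neq I} L_S\otimes L_{I\setminus S}.$$

Let $J\subset\mathcal L$ be spanned by the elements $[\xi,\eta]\otimes\zeta+\eta\otimes[\xi,\zeta]$, where $\xi,\eta,\zeta$ are iterated commutators. By the Jacobi identity, the elements with $\xi$ a single letter already span $J$. For such an element, $\eta$ and $\zeta$ involve $p+1\geq3$ letters between them, so $\varepsilon(\eta)\varepsilon(\zeta)=0$. Thus $\phi(J)=0$, and it remains to show that $\rho\in J$.

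Modulo $J$ we have
$$\xi\otimes[\eta,\zeta]\equiv[\xi,\eta]\otimes\zeta\equiv\eta\otimes[\zeta,\xi].$$
So $\xi\otimes[\eta,\zeta]$ is cyclically symmetric, and therefore $[\xi,\eta]\otimes\zeta\equiv\zeta\otimes[\xi,\eta]$. Every generator of $\mathcal L$ has a commutator in at least one factor, so the two factors may be exchanged modulo $J$.

Fix a letter $x_0$. Move it into the first factor, and then move brackets across the tensor sign. This makes any element of $\mathcal L$ congruent to $x_0\otimes\xi$ for some $\xi\in L_{I\setminus\{x_0\}}$.

Let $\pi$ send $\xi\otimes\eta$ to the class of $\xi\eta$ in the free abelian group on cyclic words. It vanishes on $J$ and is injective on $x_0\otimes L_{I\setminus\{x_0\}}$. Hence $\ker\pi=J$. Finally, $\pi(\rho)$ is the class of $\sum_{x\neq y}u_{xy}(yx-xy)=0$. ∎

Now suppose the labels include $A,B,1,3,5$, with $A,B\in Z$. The *passive part* of a tangle is what remains after deleting $A$ and $B$. Write
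$$t=\ell_{AB},\qquad a_k=\ell_{Ak},\qquad b_k=\ell_{Bk}.$$
Let $q(x)=(x^p-x)/p$ be the Fermat quotient, and put
$$\Theta=a_1q(b_3)+b_3q(a_1)-a_3q(b_1)-b_1q(a_3).$$
This is an integer-valued polynomial of degree $p+1$. Its top-degree part is
$$\tfrac1p\left(a_1b_3^p+b_3a_1^p-a_3b_1^p-b_1a_3^p\right).\tag{3}$$

**Proposition 4.2.** *Let $\varpi\in G$ have order $p$. Let $\kappa$ be an integer-valued invariant of the passive part, of degree $\leq d$, whose degree $d$ symbol is nonzero modulo $p$. Then there is no $G$-valued invariant $h$ of bottom tangles, of degree $\leq d+p+3$, with*
$$\delta_{A1}h=\delta_{A3}h=\delta_{A5}h=\delta_{B1}h=\delta_{B3}h=0,\qquad\delta_{B5}h=-\kappa\, t\,\Theta\,\varpi.$$

*Proof.* Suppose $h$ exists, and let $W$ be its symbol in degree $d+p+3$. Fix a diagram of $d$ chords on the passive arcs on which the symbol of $\kappa$ takes a value $\kappa_0$ prime to $p$. Fix also $p+2$ further points on the passive arcs: one on arc $1$, one on arc $5$, and $p$ on arc $3$. These points are the letters of $I$.

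We consider diagrams made of the $d$ fixed chords, one chord $\tau$ from $A$ to $B$, and one chord from each letter to either $A$ or $B$. Such a diagram is determined by the words read along $B$ and along $A$. Write $\langle\,\text{word on }B\mid\text{word on }A\,\rangle$ for the value of $W$ on it, and define
$$\phi(w\otimes z)=\langle w\tau\mid\tau z\rangle.$$

The 4T relation for an end $x$ moving around the chord $\tau$ reads
$$\langle wx\tau\mid\tau z\rangle-\langle w\tau x\mid\tau z\rangle=\langle w\tau\mid\tau xz\rangle-\langle w\tau\mid x\tau z\rangle.$$
Let $j$ be the arc containing the letter $x$. Since $\delta_{Aj}h=0$, Lemma 3.3 gives $\langle w\tau\mid x\tau z\rangle=\langle w\tau\mid\tau zx\rangle$. So the right side is $\phi(w\otimes[x,z])$. Adding $\phi([x,w]\otimes z)$ to both sides gives
$$\phi\big([x,w]\otimes z+w\otimes[x,z]\big)=\langle xw\tau\mid\tau z\rangle-\langle w\tau x\mid\tau z\rangle.$$
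By Lemma 3.3, this is the symbol of $\delta_{Bj}h$ on the diagram with the chord $x$ removed.

For $j=1,3$ this symbol is zero. For $j=5$ it is $-\kappa_0\varpi$ times the symbol of $t\Theta$ on the $p+2$ remaining chords that meet $A\cup B$. The symbol factors in this way because $\kappa$ sees only the $d$ fixed double points and $t\Theta$ sees only the others. In every case the value does not depend on the order of the letters in $w$ or $z$. So $\phi$ satisfies (2).

We now evaluate the sum in Lemma 4.1. Only the letter $x$ on arc $5$ can contribute.

- If $y$ lies on arc $3$, the relevant monomial is $t\,a_3b_1b_3^{p-1}$. By (3) it does not occur in $t\Theta$.
- If $y$ lies on arc $1$, the relevant monomial is $t\,a_1b_3^p$. The symbol of $t\Theta$ is then $p!/p=(p-1)!$.

Lemma 4.1 therefore gives $((p-1)!)^2\kappa_0\varpi=0$. This is a contradiction. ∎

## 5 Fermat quotients of linking numbers

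It remains to realize the base point dependence of Proposition 4.2 by a balanced invariant of higher degree. We use the fact that the Fermat quotient behaves like a derivation on products, a point of view developed by Buium [8]:
$$q(xy)=x\,q(y)+y\,q(x)+p\,q(x)q(y).$$
Put $P=a_1b_3$, $Q=a_3b_1$ and $\Delta=P-Q$, and let
$$H=\frac{P^p-Q^p}{P-Q}-1.$$
This is an integer polynomial of degree $2p-2$ in the linking numbers, and $H\Delta=p\,(q(P)-q(Q))$. Hence
$$\frac{H\Delta}{p^2}=\frac{\Theta}{p}\quad\text{in }\mathbb T.\tag{4}$$
The left side appears to have degree $2p$, but the right side has degree $p+1$. This drop in degree drives both theorems below.

**Theorem 5.1.** *For tangles with two circles and three arcs, every prime $p$ and every $d\geq0$,*
$$p^{2^d}\ \text{ divides }\ \prod_{m=d+p+4}^{d+2p+2}|R_m|.$$
*In particular $R_m$ has an element of order $p$ for some $m\leq2p+2$.*

*Proof.* Take the labels $A,B,1,3,5$, with $Z=\{A,B\}$ and $G=\mathbb T$. Let
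$$g=b_5(a_3\mu_{AB1}-a_1\mu_{AB3})+t\,(b_5\mu_{A13}+a_1\mu_{B35}+a_3\mu_{B51}).$$
This has degree $\leq4$. Lemma 3.5 gives
$$\delta_{BA}g=b_5\Delta,\qquad\delta_{B5}g=-t\Delta,$$
and $\delta_{ij}g=0$ for all other pairs with $i\in Z$.

For an integer-valued invariant $\kappa$ of the passive part, of degree $\leq d$, put $f_\kappa=\kappa Hg/p^2$. This has degree $\leq N:=d+2p+2$. The moves do not change the passive part. So by (4),
$$\delta_{BA}f_\kappa=\kappa b_5\Theta/p,\qquad\delta_{B5}f_\kappa=-\kappa t\Theta/p,$$
and the other $\delta_{ij}f_\kappa$ vanish. Thus $f_\kappa$ is $n$-balanced for $n=d+p+3$.

Subtracting an element of $C_N$ does not change any $\delta_{ij}$. So Proposition 4.2 shows that $f_\kappa\notin B_n+C_N$ whenever the symbol of $\kappa$ is nonzero modulo $p$.

For a word $w$ of length $d$ in $X_1$ and $X_3$, let $\kappa_w$ be its coefficient in the Magnus expansion of the longitude of arc $5$ in the passive part. This Milnor invariant has degree $\leq d$ [2, 14]. The $2^d$ symbols are independent modulo $p$. To see this, take arcs $1$ and $3$ to be trivial, with meridians $x_1,x_3$. Give arc $5$ double points with them so that its resolutions represent $(x_{i_1}-1)\cdots(x_{i_d}-1)$ in the group ring of their complement. On this singular tangle $\kappa_w$ is $1$ if $w=X_{i_1}\cdots X_{i_d}$, and $0$ otherwise.

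Let $V$ be the lattice spanned by the $\kappa_w$. The homomorphism $V\to B_N/(B_n+C_N)$ given by $\kappa\mapsto f_\kappa$ has kernel contained in $pV$. So its target has at least $p^{2^d}$ elements. Proposition 3.4 and (1) complete the proof. ∎

For closed links we must also control the moves at the passive strands. We do this by linking them into a closed chain.

Take the labels $A,B,1,\dots,6$, with the numerical labels read modulo $6$. Introduce formal symbols $c_{ij}$ for $i\neq j$, and write $\delta=\sum c_{ij}\delta_{ij}$. Lemma 3.5 says that
$$\delta\mu_{ijk}=\ell_{ij}(c_{jk}-c_{ik})+\ell_{jk}(c_{ki}-c_{ji})+\ell_{ki}(c_{ij}-c_{kj}).\tag{5}$$
Put $e=\ell_{56}$. For the fourteen other pairs $\{k,l\}\subset\{1,\dots,6\}$, let $\ell^0_{kl}$ be $1$ if $k$ and $l$ are adjacent modulo $6$, and $0$ otherwise. Let $\Lambda=\mathbb Z[e^{\pm1},t,a_1,\dots,a_6,b_1,\dots,b_6]$.

**Lemma 5.2.** *There is a $\Lambda$-linear combination $g$ of the $\mu_{ijk}$ such that, after the fourteen substitutions $\ell_{kl}=\ell^0_{kl}$, we have $\delta g=\Delta\,\Omega$, where*
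$$\Omega=e\,b_5(c_{BA}-c_{5A})-e\,t\,(c_{B5}-c_{25})+a_5b_5(c_{56}-c_{36}).$$

*Proof.* Make the substitutions, and work in the quotient of the free $\Lambda$-module on the $c_{ij}$ by the elements (5). We must show that $\Delta\Omega=0$ there.

The expression (5) is unchanged when $c_{ij}$ is replaced by
$$\hat c_{ij}=c_{ij}-\gamma_j-s_i\ell_{ij},$$
for any elements $\gamma_j,s_i$ of the module. For numerical labels $l$, choose
$$\gamma_l=c_{l+3,l},\qquad s_l=(c_{l,l+1}-\gamma_{l+1})/\ell_{l,l+1}.$$
Choose also $s_A=s_B=\gamma_B=0$ and $\gamma_A=c_{5A}-s_5a_5$.

By construction $\hat c_{l+3,l}=\hat c_{l,l+1}=0$. The relations (5) for the triples $(l+2,l+3,l)$ and $(l+3,l+4,l)$ give $\hat c_{l+2,l}=\hat c_{l+4,l}=0$. The triple $(l-1,l,l+1)$ then gives $\hat c_{l,l-1}=0$. So $\hat c_{kl}=0$ for all numerical $k,l$.

Write $x_k=\hat c_{kA}$ and $y_k=\hat c_{kB}$, so that $x_5=0$. Put
$$\omega_k=a_k\hat c_{AB}-t\,\hat c_{Ak},\qquad\omega'_k=b_k\hat c_{BA}-t\,\hat c_{Bk}.$$
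Unwinding the definitions gives $\Omega=e\,\omega'_5$. The relations for the triples $(A,k,l)$, $(B,k,l)$ and $(A,B,k)$ become
$$a_l\hat c_{Ak}-a_k\hat c_{Al}=\ell_{kl}(x_k-x_l),\qquad b_l\hat c_{Bk}-b_k\hat c_{Bl}=\ell_{kl}(y_k-y_l),\tag{6}$$
$$\omega'_k=\omega_k+b_kx_k-a_ky_k.\tag{7}$$

No two of $1,3,5$ are adjacent. So (6) gives
$$a_l\omega_k=a_k\omega_l,\qquad b_l\omega'_k=b_k\omega'_l\qquad(k,l\in\{1,3,5\}).$$

Next multiply the first relation in (6) by $a_m$ and sum cyclically over $k,l,m$. The left sides cancel. Hence $a_m(x_k-x_l)=0$ whenever $k$ and $l$ are adjacent and $m$ is adjacent to neither. Applying this along the path $m+2,\,m+3,\,m+4$ gives $a_m(x_{m+2}-x_{m+4})=0$. In the same way $b_m(y_{m+2}-y_{m+4})=0$. In particular
$$a_1x_3=a_3x_1=0,\qquad b_5(y_1-y_3)=0.$$

Combining these with (7),
$$\Delta\,\omega'_5=b_5(a_1\omega'_3-a_3\omega'_1)=b_5(a_1\omega_3-a_3\omega_1)+a_1a_3b_5(y_1-y_3)=0.\qquad∎$$

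**Theorem 5.3.** *Consider links with $r\geq8$ components. If $G$ has an element of prime order $p$, then $O_m(G)\neq0$ for infinitely many $m$. In particular, for every prime $p$, the group $R_m$ has an element of order $p$ for infinitely many $m$.*

*Proof.* Label eight of the components $A,B,1,\dots,6$, and let $Z$ contain all $r$ labels. The functions below involve only these eight components, so moves involving any other component leave them unchanged.

*The function.* Take $g$ from Lemma 5.2, and choose $s\geq 0$ so that $e^sg$ has polynomial coefficients. Let $M\geq s+2$ be an integer. We use two cutoff functions.

- Let $\chi$ be $1$ if $\ell_{kl}\equiv\ell^0_{kl}\pmod{p^M}$ for all fourteen pairs, and $0$ otherwise.
- Let $\psi\in\{0,\dots,p-1\}$ be the coefficient of $p$ in the $p$-adic expansion of $e$.

By Lucas' theorem,
$$\chi\equiv\bar\chi:=\prod\binom{\ell_{kl}-\ell^0_{kl}-1}{p^M-1},\qquad\psi\equiv\binom ep\pmod p.$$
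Define
$$F=\chi\,\psi\,H\,g/p^2\ \in\mathbb T,$$
with $F=0$ where $\psi=0$.

Wherever $\psi\neq0$, the $p$-adic valuation of $e$ is at most $1$. So $F$ extends to a continuous function of the variables $\ell_{ij},\mu_{ijk}\in\mathbb Z_p$. By compactness it takes finitely many values and is periodic in each variable, with period a power of $p$. Difference operators act nilpotently on such a function, because $(T-1)^{p^j}\equiv T^{p^j}-1\pmod p$ for a shift $T$. So $F$ is a finite combination of products of binomial coefficients in the $\ell_{ij}$ and $\mu_{ijk}$. Thus $F$ is an invariant of bottom tangles of finite degree.

*Its dependence on the base points.* Wherever $\chi\psi\neq0$, Lemma 5.2 shows that the coefficients of $\delta g-\Delta\Omega$ lie in $p^{M-s}\mathbb Z_p\subset p^2\mathbb Z_p$. By (4),
$$\delta F=\frac1p\,\bar\chi\binom ep\,\Theta\,\Omega.\tag{8}$$

Put $\kappa=\bar\chi\,e\binom ep$, a polynomial of degree $d=14(p^M-1)+p+1$. Consider a diagram with $p^M-1$ chords for each of the fourteen pairs and $p+1$ chords between arcs $5$ and $6$. The symbol of $\kappa$ on it is $p+1$, which is prime to $p$.

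Every coefficient of $\Omega$ is quadratic in the linking numbers. So each $\delta_{ij}F$ has degree $\leq d+p+2$, and $F$ is $n$-balanced for $n=d+p+3$. Moreover (8) gives
$$\delta_{Aj}F=0\ \text{ for all }j,\qquad\delta_{B1}F=\delta_{B3}F=0,\qquad\delta_{B5}F=-\kappa t\Theta/p.$$

*Changing the coefficients.* By (8), $pF$ is unchanged by all moves. Choose a map of sets $\iota:\mathbb T\to\mathbb T$ with $p\,\iota(x)=x$, and put
$$f=F-\iota(pF).$$
Then $\delta f=\delta F$, and $f$ takes values in the subgroup of $\mathbb T$ of order $p$. It is periodic in the same sense as $F$, so it has some finite degree $\leq N$, where we take $N\geq n$. Regard $f$ as $G$-valued by sending $1/p$ to an element $\varpi$ of order $p$.

*Conclusion.* We have $f\in B_N$, and Proposition 4.2 shows that $f\notin B_n+C_N$. By Proposition 3.4, $O_m(G)\neq0$ for some $m>n$. Since $n\to\infty$ with $M$, this happens for infinitely many $m$. The last assertion is the case $G=\mathbb T$, by (1). ∎

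A *Kontsevich invariant* over a commutative ring $\Bbbk$ is a link invariant with values in $\prod_n\mathcal A_n\otimes\Bbbk$ that sends each singular link to its chord diagram plus terms of higher degree.

**Corollary 5.4.** *For $r\geq8$, a Kontsevich invariant of $r$-component links exists over $\Bbbk$ if and only if $\Bbbk$ is a $\mathbb Q$-algebra.*

*Proof.* Existence over $\mathbb Q$ is proved in [12, 13]. Conversely, composing a Kontsevich invariant with a weight system valued in a $\Bbbk$-module integrates that weight system. If some prime $p$ is not invertible in $\Bbbk$, this contradicts Theorem 5.3 for $G=\Bbbk/p\Bbbk$. ∎

## 6 Future directions

Three questions are left open by the argument.

**Problem 6.1.** Is $R_n$ zero for knots?

The proof of Proposition 4.2 moves chord ends around each of two circles, independently of the passive strands. A knot offers no obvious substitute for this. We do not expect eight to be the least number of components, since six of them are used only to neutralize base points.

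**Problem 6.2.** Is every $\mathbb Z$-valued weight system on links the symbol of a $\mathbb Z$-valued invariant?

Such a weight system vanishes on the finite group $R_n$, so the relations found here do not obstruct it. A positive answer would mean that, modulo torsion, chord diagrams still describe the filtration integrally.

**Problem 6.3.** Find generators for $R_n$. Can it contain an element of order $p^2$?

Only one loop of the splicing operad was used above. Budney's decomposition [6] supplies many others, including the fractional Dehn twists of symmetric hyperbolic links. It would be interesting to know which of them lead to further relations.

## References

1. D. Bar-Natan, *On the Vassiliev knot invariants*, Topology 34 (1995), 423–472.
2. D. Bar-Natan, *Vassiliev homotopy string link invariants*, J. Knot Theory Ramifications 4 (1995), 13–32.
3. D. Bar-Natan and A. Stoimenow, *The fundamental theorem of Vassiliev invariants*, in Geometry and Physics, Dekker, 1997; arXiv:q-alg/9702009.
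4. P. Boavida de Brito and G. Horel, *Galois symmetries of knot spaces*, Compos. Math. 157 (2021).
5. R. Budney, *Little cubes and long knots*, Topology 46 (2007).
6. R. Budney, *An operad for splicing*, J. Topol. 5 (2012); arXiv:1004.3908.
7. R. Budney, J. Conant, R. Koytcheff and D. Sinha, *Embedding calculus knot invariants are of finite type*, Algebr. Geom. Topol. 17 (2017).
8. A. Buium, *Arithmetic differential equations*, Math. Surveys Monogr. 118, Amer. Math. Soc., 2005.
9. N. Habegger and X.-S. Lin, *The classification of links up to link-homotopy*, J. Amer. Math. Soc. 3 (1990).
10. K. Habiro, *Bottom tangles and universal invariants*, Algebr. Geom. Topol. 6 (2006).
11. M. Hutchings, *Integration of singular braid invariants and graph cohomology*, Trans. Amer. Math. Soc. 350 (1998).
12. M. Kontsevich, *Vassiliev's knot invariants*, Adv. Soviet Math. 16 (1993).
13. T. T. Q. Le and J. Murakami, *The universal Vassiliev–Kontsevich invariant for framed oriented links*, Compositio Math. 102 (1996).
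14. X.-S. Lin, *Power series expansions and invariants of links*, in Geometric Topology (Athens, GA, 1993), Amer. Math. Soc., 1997.
15. X.-S. Lin, *Finite type link-homotopy invariants*, arXiv:math/0012095.
16. A. Marino and P. Salvatore, *Non collapse of the Sinha spectral sequence for knots in $\mathbb R^3$*, arXiv:2504.16785.
17. B. Mellor and D. Thurston, *On the existence of finite type link homotopy invariants*, arXiv:math/0010206.
18. M. Polyak and O. Viro, *Gauss diagram formulas for Vassiliev invariants*, Int. Math. Res. Not. (1994).
19. T. Stanford, *Some computational results on mod 2 finite-type invariants of knots and string links*, Geom. Topol. Monogr. 4 (2002), 363–376.
20. V. A. Vassiliev, *Cohomology of knot spaces*, Adv. Soviet Math. 1 (1990).
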